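\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\mbar}{\overline{M}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\vso}{\mathcal{O}^{\mathrm{vir}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\ul}{\underline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Hom}{Hom}
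\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Quantum $K$-theory: singular targets and cobordism]
{Quantum $K$-theory: singular targets and the lift to cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the quantum $K$-ring of Givental and Lee in two directions. The
target may be any projective local complete intersection whose sheaf $T^1$ is
nef on rational curves, for instance a complete intersection with arbitrary
singularities. For all these targets the ring is the Todd specialization of a
commutative and associative deformation of integral complex cobordism. This
lift is graded when $-K_X$ is nef. Examples show that the condition on $T^1$
cannot be dropped, and that in general no graded lift exists.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the scope of the quantum $K$-product. We show that it
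exists for many singular varieties, and that it comes from a product on
complex cobordism with integer coefficients.

We first recall the smooth case. Euler characteristics on
$\mbar_{0,n}(X,\beta)$, taken against the virtual structure sheaf, define the
quantum $K$-invariants of a smooth projective variety $X$. The product is
determined by
\begin{equation}\label{e:lee}
 ((a*b,c))=\sum_{\beta,n}\frac{Q^\beta}{n!}
 \la a,b,c,t,\dots,t\ra_{0,n+3,\beta},
\end{equation}
where $((a,c))$ is the same series with $b=1$. The main theorem of Lee
\cite[\S5.1]{Lee}, due to Givental \cite{Gi} for convex $X$, says that $*$ is
a commutative and associative deformation of $K(X)_\qq$.

Our first extension weakens smoothness. Let
$T^1_X=\mathcal{E}xt^1(\Omega_X,\so_X)$. Call a projective scheme $X$
\emph{admissible} if it is a local complete intersection and
\[
 H^1\bigl(\pp^1,f^*T^1_X\otimes\so(-1)\bigr)=0
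 \quad\text{for every } f:\pp^1\to X.
\]
This holds for every local complete intersection whose singular locus
contains no rational curve. It also holds for the zero scheme of a regular
section of a globally generated bundle on a smooth variety, because $T^1_X$ is
then a quotient of that bundle. Thus all complete intersections, reduced or
not, and all fibres of semistable degenerations are admissible. We prove that
\emph{the topological $K$-ring of an admissible scheme has a canonical
commutative and associative quantum deformation}. It is Lee's ring when $X$ is
smooth, and specialization in a flat family is a ring homomorphism.

Our second extension is new already for smooth $X$. Lee suggested that his
theory is an instance of Morava's quantum generalized cohomology \cite{Mo}. We
prove that \emph{the quantum $K$-ring of an admissible scheme is the Todd
specialization of a commutative and associative deformation of $MU^*(X)$}.
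No prime is inverted. The lift is graded if $-K_X$ is nef, and for a Fano
manifold it also specializes to quantum cohomology. Both extensions are stated
in Theorem~\ref{t:main}. One would like to have them for all local complete
intersections, and with a grading for all $X$. Section~\ref{ss:sharp} shows
that both of these stronger statements are false.

We now describe the closest earlier work. Coates and Givental \cite{CG}
defined quantum cobordism over $\qq$. Its Todd specialization is the ``fake''
quantum $K$-theory and not Lee's. Abouzaid, McLean and Smith \cite{AMS}
constructed quantum products for symplectic manifolds in $K$-theory and in
$K(n)$-local theories. Bouaziz, Huq-Kuruvilla and Lee \cite{BHL} gave an
algebraic framework for smooth projective targets. Neither covers $MU$.
Abouzaid and Bai \cite{AB} defined invariants in $MU$ by resolving
singularities. Their multiplicativity and their relation to the other theories
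are recorded as open in \cite[\S1.2]{BHL}. By Proposition~\ref{p:nograding},
no construction that preserves degrees can recover Lee's ring in general.

The main new step is to attach manifolds to the isotropy strata so that the
total Todd class is exactly the virtual structure sheaf (Theorem~\ref{t:K}).
For singular $X$ we then work relative to one evaluation map, which avoids
Poincar\'e duality. Several ideas are borrowed. Perturbation by equivariant
polynomials is due to Fukaya--Ono, Parker and Bai--Xu \cite{FO,Pa,BX}, and
resolving the perturbed zero locus is the idea of \cite{AB}. The description of
genus zero virtual classes through a convex normal bundle goes back to
\cite{Ko,KKP}. Localization on graph spaces comes from \cite{GL}, and our use
of it resembles Okounkov's treatment of the gluing operator \cite{Ok}.

\section{Virtual cobordism class}

In this section we attach to the zero locus of a section on a smooth stack a
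cobordism class on its coarse space. The class is multiplicative and lifts the
virtual structure sheaf.

\subsection{Preliminaries}
We work over $\cc$. Stacks are separated Deligne--Mumford stacks with
quasi-projective coarse space $\pi:Y\to\ul Y$. The functor $\pi_*$ is exact and
commutes with base change. ``Locally'' means \'etale locally on $\ul Y$.
Actions of linear algebraic groups on stacks are meant in the $2$-categorical
sense, and are assumed linearizable on the coarse space.

Let $h$ be a complex oriented, graded commutative cohomology theory. The
bivariant group $h(Z\to X)$ of \cite{FM} is the cohomology of $X\times A$ with
supports in $Z$, for a closed embedding over $X$ with $A$ smooth. We take the
direct sum over all degrees. These groups have products, proper push-forwards
and base change, and smooth morphisms have orientation classes. For smooth $X$
one gets the Borel--Moore homology $h_*(Z)$. Equivariant groups are defined by
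the Borel construction. For a section $u$ of a bundle $F$, we write $e(F,u)$
for the Euler class supported on its zero locus.

$K$-theory is oriented by $e(F)=\lambda_{-1}F^\vee$. We write $K_\circ^H$ for
the Grothendieck group of $H$-equivariant coherent sheaves. It is homotopy
invariant and has a localization sequence \cite{Th}. The map $K_\circ\to K_*$
commutes with proper push-forward, smooth pull-back, Gysin maps and Euler
classes \cite{BFM,FM}.

\subsection{Charts}
A \emph{chart} $\bY=(Y,E,s)$ is a smooth stack with a vector bundle and a
section. Let $Z$ be the zero stack. Its virtual structure sheaf $\vso$ is the
class of the Koszul complex of $s$. Let $\Ob$ be the cokernel of
$ds:T_Y|_Z\to E|_Z$. The stabilizer $G_z$ of $z\in Z$ acts on $T_z=\ker ds(z)$
and on the fibre $\Ob_z$. A superscript $m$ denotes the moving part of a
representation, that is, the complement of its invariants.

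A \emph{morphism} $\bY'\to\bY$ is a map $f:Y'\to Y$ together with
$\theta:E'\to f^*E$ such that $\theta s'=f^*s$. It is \emph{strict} if, at each
point of $Z'$, it is surjective on stabilizers and bijective on $T^m$ and
$\Ob^m$. It is \emph{smooth} if it is moreover surjective on $T$ and bijective
on $\Ob$. These conditions are open on $Z'$. Indeed, near a strict point the
cone of the map of tangent complexes is represented by bundles with trivial
action, and $f$ together with some invariant functions embeds a local cover
of $Z'$.

By Luna's lemma, locally $Y=[U/G_z]$, where $U$ is the pull-back of $T_zY$
along an \'etale map to $T_zY/G_z$, and $E=U\times E_z$. Write $s=(s_0,s_1)$
according to $E_z=\Ob_z\oplus\operatorname{im}ds(z)$, and make $s_1$ part of a
coordinate system. The inclusion of the chart $(\{s_1=0\},\Ob_z,s_0)$ and the
projection onto it are smooth morphisms which identify the pairs $(Z,\Ob)$.
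Section~\ref{ss:con} uses only these pairs. So in local arguments we may assume
that the chart is \emph{minimal}, meaning $ds(z)=0$. A smooth morphism of
minimal charts is locally a projection $\bY\times\af^k\to\bY$, up to a finite
group acting trivially. In particular $\ul Z'\to\ul Z$ is smooth.

A \emph{type} is a triple $\tau=(G,V,W)$, where $G\subset GL(V)\times GL(W)$ is
finite and $V^G=W^G=0$. Its \emph{size} is $|\tau|=\dim V+\dim W$. The type of
a point $z$ consists of $T_z^m$, $\Ob_z^m$ and the image of $G_z$. Products of
types are defined by $(G\times G',V\oplus V',W\oplus W')$.

\begin{lemma}\label{l:unique}
A type has a unique decomposition into indecomposable factors.
\end{lemma}

\begin{proof}
The space of a factor is the fixed space of the complementary normal subgroup,
so it is a sum of isotypic components of $V\oplus W$. A projector $e$ onto such
a sum defines a factor exactly when $G$ is stable under $g\mapsto eg+1-e$.
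These projectors form a Boolean algebra. Take its atoms.
\end{proof}

Let $N_\tau$ be the normalizer of $G$ in $GL(V)\times GL(W)$. It is reductive.
The group $\Gamma_\tau=N_\tau/G$ acts on $[V/G]$ with quotient $[V/N_\tau]$.
For indecomposable $\tau$, choose a finite dimensional graded $N_\tau$-stable
space $F_\tau$ of generators of the $\cc[V]^G$-module $(\cc[V]\otimes W)^G$.
For other types take the direct sum over the factors. The degree one part of
$F_\tau$ is $A_\tau=\Hom_G(V,W)$. Define
\[
 \bL_\tau=([V/G],W,0),\qquad
 \bU_\tau=\bigl([V/G]\times F_\tau,\ W,\ (v,\varphi)\mapsto\varphi(v)\bigr).
\]
A chart is \emph{generic} if $\pi_*\Ob=0$. The charts $\bU_\tau$ are generic,
and so are products of generic charts.

\begin{lemma}\label{l:local}
The following statements hold locally.
\begin{enumerate}
\item Near a point of type $\tau$ there is a strict morphism to $\bU_\tau$.
\item Let $\bY$ be generic, and let $s_a$, $a\in\af^k$, be a family of sections
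with $s_0=s$. Then $(Y\times\af^k,E,s_a)\cong\bY\times\af^k$ over $\af^k$, by an
isomorphism which is the identity at $a=0$.
\item A strict morphism $\bY'\to\bY$ of generic charts extends to a smooth
morphism $\bY'\times\af^k\to\bY$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a minimal chart let $v:U\to V$ be the moving coordinates. The
$W$-component of $s$ is $y\mapsto\varphi_y(v(y))$ for an invariant map
$\varphi:U\to F_\tau$. Take $(v,\varphi)$ and the projection to $W$.

(2) By genericity every invariant section of $E$ has the form $\xi(s)+bs$, with
an invariant vector field $\xi$ and an invariant endomorphism $b$. So one can
solve $s_a\circ\psi_a=\theta_as$ order by order in $a$, with equivariant
$\psi_a,\theta_a$ equal to the identity at $a=0$. Equivariant maps from $U$ to a
representation form a finite module over the invariants. We therefore have
algebraic equations in finitely many invariant functions, and Artin
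approximation \cite{Ar} gives a local solution.

(3) Take both charts minimal. The fibres of $E$ and $E'$ have no invariants, so
$\theta$ is invertible. The map $p(y,a)=f(y)+a$, with $a\in(T_zY)^{G_z}$, is
smooth. Apply (2) to $p^*s$.
\end{proof}

In $\bU_\tau$ the points of type $\tau$ are those with $v=0$ and
$d\varphi(0)=0$. All other points have smaller size. It follows that in any
generic chart the size is upper semicontinuous, finitely many types occur, and
the points of type $\tau$ form a smooth locally closed subscheme
$S_\tau\subset\ul Z$. Moreover
\begin{equation}\label{e:codim}
 \dim S_\tau=\dim Y-\rk E-c_\tau,\qquad c_\tau=\dim V-\dim W+\dim A_\tau .
\end{equation}
Identifications of the type of a point with $\tau$, taken modulo $G$, form a
$\Gamma_\tau$-torsor over $S_\tau$.

\subsection{The construction}\label{ss:con}
A \emph{seed} assigns to each indecomposable type $\tau$ a smooth projective
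$\Gamma_\tau$-scheme $B_\tau$, possibly empty or disconnected, with an
equivariant vector bundle $\cE$ and an equivariant ample line bundle $L$. For
other types take the product of the $B$'s of the factors, the direct sum of the
$\cE$'s and the tensor product of the $L$'s. The trivial type gets a point.

For a generic chart let $R^\circ_\tau\to S_\tau$ be the associated bundle with
fibre $B_\tau$, and put $R^\circ=\coprod_\tau R^\circ_\tau$. The triple
$(R^\circ,\cE,L)$ commutes with strict pull-back and with products.

A \emph{completion} is a smooth scheme $R$ containing $R^\circ$ as a dense open
subset, with a proper morphism $\rho:R\to\ul Z$ extending the given one. It
comes with an extension of $\cE$ to a vector bundle, and of $L$ to a
$\rho$-ample $\qq$-line bundle. Two completions are called equal if the
identity of $(R^\circ,\cE,L)$ extends to an isomorphism. Such an extension is
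unique. Being polarized, completions satisfy smooth descent on $\ul Z$.

\begin{lemma}\label{l:lattice}
Let $j:S_\sigma\to\ul Z$ be a stratum, and let $\mathcal V$ be the bundle on it
associated with a representation of $\Gamma_\sigma$. Then $j_*\mathcal V$ is an
increasing union of coherent subsheaves $\Lambda_l$ whose formation commutes
with smooth morphisms of generic charts.
\end{lemma}

\begin{proof}
Work on the reduced closure of the stratum in the stack $Z$. The images of
$\Omega_Z$ and $\Ob$ in the direct images of the bundles $V^\vee$ and $W$ are
coherent extensions of these bundles. They commute with smooth morphisms,
since differentials of invariant functions have no moving part. Every
representation of $N_\sigma$ embeds in a sum of tensor products of $V$, $W$ and
their duals. Fix such an embedding. Taking duals, tensor products modulo
torsion, sums, an intersection and $\pi_*$ gives a coherent extension
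$\Lambda_0\subset j_*\mathcal V$. Put
$\Lambda_l=\mathcal Hom(I^l,\Lambda_0)$, where $I$ is the reduced ideal of the
boundary in the closure of $S_\sigma$.
\end{proof}

We use functorial resolution \cite{Te}. It assigns to a reduced scheme of
finite type over $\cc$ a sequence of blow-ups, with centres over the singular
locus, whose result is smooth. The sequence commutes with smooth morphisms
after omitting empty blow-ups.

\begin{proposition}\label{p:completion}
For every seed, one can choose completions $R(\bY)$ of all generic charts which
commute with strict pull-back and with products.
\end{proposition}

\begin{proof}
We use induction on the size. Over points of size $0$ there is nothing to do.
Suppose that the statement holds over all points of size less than $n$, and let
$|\tau|=n$. By Lemma~\ref{l:local}, a neighbourhood of $S_\tau$ in any generic
chart has a smooth cover, pulled back from the coarse space, with a smooth
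morphism to $\bU_\tau$. By descent it suffices to extend the completion over all
of $\bU_\tau$ in such a way that
\begin{equation}\label{e:fg}
 f^*R=g^*R\quad\text{for all smooth morphisms } f,g:\bY\to\bU_\tau .
\end{equation}
Compatibility with strict morphisms then follows from Lemma~\ref{l:local}(3).
By induction \eqref{e:fg} holds away from $S_\tau$.

\emph{The decomposable case.} Let $\tau_1,\dots,\tau_r$, $r\ge2$, be the
indecomposable factors. The completions $R_i=R(\bU_{\tau_i})$ are already
defined. Put $R(\bU_\tau)=\prod R_i$, which extends the previous choice.

We check \eqref{e:fg} near a point $z$ of type $\tau$. We may assume that $\bY$
is \'etale over $\bU_\tau\times\af^k$ and that $f$ is the projection. By
Lemma~\ref{l:unique}, after permuting isomorphic factors, $g$ maps each group
$G_i$ to itself. Its $i$-th component $g_i$ is then invariant under
$G'=\prod_{j\ne i}G_j$, and
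\[
 g_i^*s_i=\theta_{ii}s_i+\sum_{j\ne i}\theta_{ij}s_j .
\]
Both $\theta_{ii}$ and the last sum are $G'$-invariant, and the sum vanishes on
the scheme $\{s_j=0,\ j\ne i\}$. Hence $(g_i,\theta_{ii})$ descends to the
quotient by $G'$ and pulls back to a strict morphism of generic charts
\[
 \bU_{\tau_i}\times\prod_{j\ne i}R_j\times\af^k\longrightarrow\bU_{\tau_i},
\]
defined over a neighbourhood of $z$. All sizes here are less than $n$. So this
morphism lifts to $\prod_jR_j\times\af^k\to R_i$, respecting the $i$-th factors
of $\cE$ and $L$. Together the lifts give a morphism $f^*R\to g^*R$ extending
the identity. By symmetry it is an isomorphism.

\emph{The indecomposable case.} The component $R^\circ_\tau$ is already proper.
Let $R_\sigma$ be the completion of another $R^\circ_\sigma$ over the complement
of $S_\tau$ in $\bU_\tau$. Choose $k$ such that $L^k$ is a relatively very ample
line bundle on $R_\sigma$ and $\cE\otimes L^k$ is relatively generated. The
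sheaves $\rho_*L^k$ and $\rho_*(\cE\otimes L^k)$ lie in sheaves $\Lambda_l$ and
$\Lambda'_l$ of Lemma~\ref{l:lattice}, for some $l$. Extend them across $S_\tau$
by the largest subsheaves $\mathcal A\subset\Lambda_l$ and
$\mathcal A'\subset\Lambda'_l$ with these restrictions.

Take the reduced closure of $R_\sigma$ in $\pp(\mathcal A)$. Extend $\cE$ to it
by the image of $\rho^*\mathcal A'\otimes\so(-1)$ in the direct image of $\cE$.
Resolve singularities. On each component blow up the Fitting ideal of this
extension of index $\rk\cE$, which makes it locally free modulo torsion. Then
resolve again. All centres lie over $S_\tau$. Extend $L^k$ by
$\so(1)(-\sum\epsilon_iD_i)$, where the $D_i$ are the exceptional divisors and
the rational numbers $\epsilon_i$ are chosen to make it relatively ample.

With the same $k$ and $l$, these steps make sense on $\bY\sqcup\bU_\tau$. They
commute with the two smooth surjections $f\sqcup\mathrm{id}$ and
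$g\sqcup\mathrm{id}$ onto $\bU_\tau$, including the numbering of the blow-ups.
This proves \eqref{e:fg}.

It remains to check products at a point $(z_1,z_2)$ of size $n$. If both types
are nontrivial, this follows from the definition in the decomposable case. If
one is trivial, the projection to the other factor is smooth.
\end{proof}

Note that an indecomposable $B_\tau$ of size $n$ enters the $n$-th step only
through the component $R^\circ_\tau$. So the seed may be chosen in the course of
the induction.

\begin{definition*}
Let $\bY$ be a chart, possibly with an action of a group $H$. Choose an
equivariant vector bundle $F$ on $\ul Y$ and a map $\phi:F\to\pi_*E$ which is
onto $\pi_*\Ob$. Let $u$ be the tautological section on the total space of $F$.
The \emph{unfolding}
\[
 \bY_F=(\pi^*F,\ E,\ s+\phi(u))
\]
is generic near $u=0$. With $R=R(\bY_F)$ put
\[
 [\bY]=\rho_*\bigl(e(\cE)\,e(F,u)\cap[R]\bigr)\in h_*^H(\ul Z).
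\]
The same formula defines a class in $K^H_\circ(\ul Z)$.
\end{definition*}

Here $H$ acts on $(R,\cE)$ because $H\times\bY_F\to\bY_F$ is a smooth morphism.

\subsection{Basic properties}

\begin{proposition}\label{p:basic}
The class $[\bY]$ is independent of the unfolding and commutes with change of
group. It has the following properties.
\begin{enumerate}
\item If $Y$ is a scheme and $E=0$, then $[\bY]=[Y]$.
\item $[\bY_1\times\bY_2]=[\bY_1]\times[\bY_2]$.
\item If $(f,\theta)$ is a smooth morphism with $f$ smooth and $\theta$
equivariantly split surjective, then $[\bY']=f^*[\bY]$.
\item Let $i:B'\to B$ be a closed embedding of smooth schemes, and let
$Y\to B$ be transverse to it. Then $[\bY\times_BB']=i^![\bY]$.
\item If $\sigma$ is a section of a bundle $F'$ on $\ul Y$, the class of
$(Y,E\oplus\pi^*F',(s,\sigma))$ is $e(F',\sigma)\cap[\bY]$.
\end{enumerate}
\end{proposition}

\begin{proof}
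By Lemma~\ref{l:local}(2), $\bY_{F_1\oplus F_2}$ is locally the product of
$\bY_{F_1}$ with a fibre of $F_2$. Hence $u_2$ is a transverse section on
$R(\bY_{F_1\oplus F_2})$, with zero locus $R(\bY_{F_1})$. This gives the
independence. The same argument proves (4), if $F\to\pi_*E$ is chosen
surjective. For (1) take $F=0$, and for (2) take the product of two unfoldings.
For (3), pull back an unfolding of $\bY$ and lift it by the splitting. The
induced morphism of unfoldings is smooth near $u=0$. For (5), unfold by
$F\oplus F'$. The projection to $\bY_F$ is smooth and is an isomorphism on zero
loci, on which $u'=-\sigma$.
\end{proof}

The class $\pi_*\vso$ has the same properties, by the standard properties of
Koszul complexes.

\subsection{Comparison with the virtual structure sheaf}
For a subgroup $G\subset G_z$, let $\delta(G)$ be the dimension of the
$G$-moving part of the virtual representation $T_z-\Ob_z$.

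\begin{theorem}\label{t:K}
The seed can be chosen so that the following hold for every chart.
\begin{enumerate}
\item $[\bY]=\pi_*\vso$ in $K_\circ^H(\ul Z)$.
\item If $\delta(G)\ge0$ for all $z$ and $G$, then $[\bY]$ is homogeneous of the
virtual dimension.
\item If $\delta(G)>0$ whenever $G\ne1$, then in rational homology $[\bY]$ is
the virtual fundamental class.
\end{enumerate}
\end{theorem}

Put $\kappa(\bY)=[\bY]-\pi_*\vso$ and
$\kappa_\tau=\kappa(\bL_\tau)\in K_\circ^{\Gamma_\tau}(V/G)$. The \emph{ambient
size} of a chart is the maximum of $\dim(T_yY\oplus E_y)^m$ over $y\in Y$. For
ambient size at most $n$, the class is defined after the $n$-th step of
Proposition~\ref{p:completion}.

We use the following observation repeatedly. Let $\iota$ be the inclusion of the
vertex of a cone which is contracted by a central $\cc^*$. Then $\iota_*$ is
injective on equivariant $K_\circ$. Indeed, one recovers a class by pushing
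forward to the vertex one weight at a time.

\begin{lemma}\label{l:global}
If $\kappa_\sigma=0$ for $|\sigma|\le n$, then $\kappa$ vanishes on all
equivariant charts of ambient size at most $n$.
\end{lemma}

\begin{proof}
We use induction on $n$. The locus $S\subset Y$ where
$\dim(T_yY\oplus E_y)^m=n$ is locally $[U^{G_y}/G_y]$. It is closed and smooth,
and it is a gerbe over $\ul S$. Let $D\to Y\times\af^1$ be the deformation to
the normal bundle $N_S$, and pull back $(E,s)$ to it. This is an
$H\times\cc^*$-equivariant chart, whose ambient size off $S\times\af^1$ is less
than $n$. By induction, localization and homotopy invariance,
\[
 \kappa(D)=\iota_*(\alpha\times[\af^1]),\qquad
 \alpha\in K_\circ^{H\times\cc^*}(\ul{Z\cap S}).
\]
Restriction to $1$ and to $0$ gives $\kappa(\bY)=\iota_*\alpha$ and
$\kappa(N_S,E|_S,s|_S)=\iota_*\alpha$.

The section $s|_S$ lies in the invariant part of $E|_S$, which descends to
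$\ul S$. By Proposition~\ref{p:basic}(5), the second class is therefore an Euler
class applied to $\kappa(N_S,E|_S^m,0)$. Consider the part of $S$ where
$(N_S,E|_S^m)$ has type $\sigma$. After pull-back to the $\Gamma_\sigma$-torsor
of frames, this chart has a smooth equivariant morphism to $\bL_\sigma$. So its
$\kappa$ vanishes. Hence $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:K}]
For (1) it suffices to arrange that all $\kappa_\tau$ vanish. This is clear for
the trivial type. Assume it for sizes less than $n$, and let $|\tau|=n$. Put
$A=A_\tau$, and consider the chart
\[
 \mathbf A=\bigl(A\times[V/G],\ W,\ (a,v)\mapsto av\bigr).
\]
By Lemma~\ref{l:global}, $\kappa(\mathbf A)$ vanishes where $v\ne0$. So it equals
$\iota_*(\xi\otimes\so_A)$ for a virtual representation $\xi$ of $\Gamma_\tau$.
Restricting to $a=0$ gives $\kappa_\tau=\iota_*\xi$.

Suppose that $\tau$ is decomposable. Taking global sections, we see that $\xi$
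is the difference of the graded characters of
\[
 R\Gamma\bigl(R(\bU_\tau),\Lambda^\bullet\cE^\vee\otimes
 \operatorname{Kos}(u)\bigr)
 \quad\text{and}\quad(\cc[V]\otimes\Lambda^\bullet W^\vee)^G .
\]
By the K\"unneth formula, both are the tensor products of the corresponding
complexes for the factors of $\tau$, compatibly with permutations of the
factors. The supertrace of $(g_1,\dots,g_r)$ composed with an $r$-cycle on a
tensor power is the supertrace of the product of the $g_i$ on one factor. The
characters agree for each factor, so $\xi=0$.

Suppose that $\tau$ is indecomposable, and compute $\xi$ with the provisional
choice $B_\tau=\emptyset$. We claim that $\lambda_{-1}A^\vee$ divides $\xi$.

Let $a\ne0$. Choose $G$-stable complements to its kernel and image, and let
$H_a\subset\Gamma_\tau$ preserve $a$ and both complements. The fibre of
$\mathbf A$ over $a$ has a smooth $H_a$-equivariant morphism to $\bL_\sigma$,
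where $\sigma$ is the smaller type formed by $\ker a$ and $\coker a$. Hence
$\iota_*(\xi|_{H_a})=0$. The scalars on $\ker a$ are central in $H_a$, so
$\xi|_{H_a}=0$. The stabilizer of $a$ is a semidirect product of $H_a$ with a
unipotent group. Thus the equivariant $K$-group of the orbit of $a$ is the
representation ring of $H_a$, and $\xi$ vanishes on that orbit.

We now argue as in \cite{AtB}. There are finitely many orbits in $A$. The normal
space at $a$ is $\Hom_G(\ker a,\coker a)$, on which the scalars on $\ker a$ have
weight $-1$. Its Euler class is therefore not a zero divisor. Adding one orbit
at a time, the localization sequence and the self-intersection formula show
that $\xi$ vanishes on $A\setminus0$. So $\xi=\eta\,\lambda_{-1}A^\vee$ for some
$\eta$, as claimed.

A choice of $(B_\tau,\cE)$ adds
$\chi(B_\tau,\lambda_{-1}\cE^\vee)\,\lambda_{-1}A^\vee$ to $\xi$. It remains to
realize $-\eta$ as such an Euler characteristic. A point gives $1$, and
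$(\pp^1,\so(-1))$ gives $-1$. For a representation $\Sigma$, let $\pp(\Sigma)$
be the projective space with $H^0(\so(1))=\Sigma$. The sheaves $\Omega^i(1)$ are
acyclic for $i>0$. Hence
\[
 \bigl(\pp(\Sigma)\times\pp^1,\ T_{\pp(\Sigma)}\oplus\so_{\pp(\Sigma)}(-1)\bigr)
 \quad\text{gives}\quad\dim\Sigma-\Sigma .
\]
Products and disjoint unions of these pairs realize every virtual
representation, with $\dim B=\rk\cE$ on each component. Multiplying by copies of
$(\pp^1,0)$, we realize $-\eta$ with
\[
 \dim B_\tau-\rk\cE=\max(c_\tau,0).
\]
This proves (1).

The hypotheses of (2) and (3) are open, so they hold on an unfolding near $u=0$.
For a factor $\tau_i$ of the type of a point, $\dim V_i-\dim W_i$ is a value of
$\delta$. Under (2) we get $c_{\tau_i}\ge0$, and \eqref{e:codim} shows that every
component of $R$ contributes in the virtual dimension. Under (3) all nontrivial
strata have less than the virtual dimension. On the trivial stratum the
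stabilizers are trivial and the section is transverse. So
$\rho_*(e(\cE)\cap[R])$ is the fundamental class of the unfolded zero locus,
which is its virtual class.
\end{proof}

From now on the seed and the completions are fixed. They do not depend on any
target variety.

\section{Axioms of virtual classes over a singular base}

Let $X$ be a closed subscheme of a smooth quasi-projective variety $P$.
Everything in this section may be equivariant for $T=\cc^*$. We assume that
equivariant coherent sheaves on our stacks are quotients of equivariant vector
bundles. This holds for spaces of stable maps, by their quotient description in
\cite[Appendix A]{GP}, and it is preserved by the operations below.

\subsection{Presentations}
A \emph{presentation} $\bM$ over $(P,X)$ consists of a smooth morphism $Y\to P$,
a closed substack $M$ of $Y_X=Y\times_PX$ with ideal $I$, a vector bundle $\cN$
on $M$, and a surjection $\nu:\cN^\vee\to I/I^2$. A chart with $Y$ smooth over
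$P$ induces a presentation with $M=Z\cap Y_X$.

An \emph{equivalence} $\bM'\to\bM$ is a smooth $P$-morphism $f:Y'\to Y$ mapping
$M'$ to $M$, with a surjection $\theta:\cN'\to f^*\cN$ compatible with $\nu'$
and $\nu$. We require that $T_f|_{M'}\to\ker\theta$ be onto, and that $M'\to M$
be pulled back from a tower of affine bundles over $\ul M$. Smooth pull-back
then identifies $h(\ul M\to X)$ with $h(\ul M'\to X)$. Equivalences are closed
under composition and fibre products.

An \emph{affine model} of $\bM$ is a chart $\bY'$ with affine coarse space,
together with an equivalence from its induced presentation to $\bM$. On a stack
with affine coarse space, equivariant vector bundles are projective objects. We
use this freely.

Affine models exist. By Jouanolou's device (see \cite[\S2]{Ho} for the
equivariant form), some affine bundle over $\ul Y$ is an affine scheme. So
assume that $\ul Y$ is affine. Then $\cN$ is a summand of $\mathcal V|_M$ for a
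bundle $\mathcal V$ on $Y$. Let $f:Y'\to Y$ be the smooth affine morphism
classifying idempotents of $\mathcal V$, and embed $M$ in $Y'$ by the projector
onto $\cN$. Splitting the conormal sequence gives an equivalent presentation
with $\cN'=\cN\oplus T_f|_M$. This bundle extends to a bundle $E$ on $Y'$. Lift
$\nu'$ to a section $s$ of $E$. By Nakayama's lemma $M$ is open and closed in
$Z\cap Y'_X$. Remove the complement by inverting an invariant function.

\begin{definition*}
Choose an affine model $\bY'$, and regard $[\bY']$ as an element of
$h(\ul Z'\to P)$. Its base change to $X$ is the \emph{virtual class}
\[
 [\bM]\in h(\ul M'\to X)=h(\ul M\to X).
\]
\end{definition*}

\subsection{Equivalences}

\begin{proposition}\label{p:equiv}
The class $[\bM]$ is independent of the affine model and is preserved by
equivalences. If $Y$ is a scheme, $M=Y_X$ and $\cN=0$, it is the orientation
class.
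\end{proposition}

\begin{proof}
Two affine models are dominated by an affine model of their fibre product. So it
suffices to treat an equivalence $(f,\theta)$ between the presentations induced
by two affine charts. Extend $\theta$ to $E'\to f^*E$. On $Y'_X$ the difference
$\theta s'-f^*s$ lies in $I'^2f^*E$. Since $s'$ generates $I'$, we can correct the
extension so that the difference vanishes on $Y'_X$. After shrinking, $\theta$ is
split surjective. Hence there is a section $s''$, equal to $s'$ on $Y'_X$, with
$\theta s''=f^*s$.

Proposition~\ref{p:basic}(3) applies to $s''$ near $M'$. The line joining $s'$
and $s''$ is a chart over $P\times\af^1$ whose zero locus over $X\times\af^1$ is
$M'\times\af^1$. By Proposition~\ref{p:basic}(4) and homotopy invariance, $s'$
and $s''$ give the same class over $X$. The last assertion follows from
Proposition~\ref{p:basic}(1).
\end{proof}

\subsection{Gluing}
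Let $\bM_1$ be a presentation over $(P,X)$, and $\bM_2$ one over $(P',X')$. Let
$g:Y_2\to P$ map $M_2$ to $X$. A \emph{gluing} is a presentation of
$M=M_1\times_XM_2$ in $Y_1\times_PY_2$, over $(P',X')$, with an exact sequence
\[
 0\to\cN_2^\vee\to\cN^\vee\to\cN_1^\vee\to0 .
\]
We require that $\nu_2,\nu,\nu_1$ map this sequence to the conormal sequence of
$M\subset Y_1\times_PM_2\subset(Y_1\times_PY_2)_{X'}$.

\begin{proposition}\label{p:glue}
For a gluing, $[\bM]=g^*[\bM_1]\cdot[\bM_2]$. In particular, virtual classes
commute with any base change $(P',X')\to(P,X)$.
\end{proposition}

\begin{proof}
Choose affine models $\bY'_i$, with maps $\theta_i$, and split the sequence over
$M'_1\times_XM'_2$. The map $\theta_1\oplus\theta_2$ is compatible with $\nu$ up
to a homomorphism from $\cN_1^\vee$ to the image of $E_2^\vee$ in the conormal
sheaf. Lift this error to $E_2^\vee$ and use it as an off-diagonal entry. This
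makes $\bY_1'\times_P\bY'_2$ an affine model of $\bM$. By
Proposition~\ref{p:basic}(2) and (4), its class is
$\Delta_P^!([\bY'_1]\times[\bY'_2])=g^*[\bY'_1]\cdot[\bY'_2]$. Now restrict to
$X'$. Base change is the case $Y_2=P'$, $M_2=X'$.
\end{proof}

\section{Quantum invariants}

\subsection{Definition of the invariants}\label{ss:def}
Let $X$ be admissible, and embed it in a product $P$ of projective spaces, with
normal bundle $N$. The sequence $T_P|_X\to N\to T^1_X\to0$ shows that
$H^1(\pp^1,f^*N(-1))=0$ for all $f:\pp^1\to X$. By induction on the number of
components,
\begin{equation}\label{e:convex}
 H^1(C,f^*N(-x))=0
\end{equation}
for every map from a genus zero prestable curve $C$ and every smooth point $x$.
This is the only use of the condition on $T^1_X$.

Let $\beta\in H_2(X,\zz)$ be effective, and let $J$ be a finite set. Consider the
graph spaces with markings $\{0,1,2,3\}\sqcup J$,
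\[
 M=\mbar_{0,4+|J|}(X\times\pp^1,(\beta,1))\ \subset\
 Y=\mbar_{0,4+|J|}(P\times\pp^1,(\beta,1)).
\]
The $i$-th evaluation has components $\ev_i$ in $P$ and $p_i$ in $\pp^1$. The
map $\ev_0:Y\to P$ is smooth, by homogeneity. Let $\varpi$ be the projection from
the universal curve. By \eqref{e:convex},
\[
 \cN=\varpi_*f^*N(-x_0)
\]
is a vector bundle on $M$ compatible with base change. Pulling back the
equations of $X$ gives a map $f^*N^\vee\to\varpi^*(I/I^2)$ which vanishes along
$x_0$, and hence $\nu:\cN^\vee\to I/I^2$. It is surjective because $M$ is,
locally, the largest substack of $Y_X$ over which $f$ lands in $X$. We get a
presentation $\bM$ over $(P,X)$.

The class $[\bM]$ is independent of the embedding. Indeed, two embeddings are
dominated by their product, so let $P'=P\times P_2$. Near $M$ the map
$Y'\to Y\times_PP'$ is smooth. Its relative tangent bundle is
$\varpi_*f^*T_{P_2}(-x_0)=\ker(\cN'\to\cN)$. So it is an equivalence onto a base
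change of $\bM$.

Fix finitely many classes $e_i\in h^*(X)$ of pure parity, and put
$t=\sum t_ie_i$. The variable $t_i$ has the parity of $e_i$, and odd variables
square to zero. Let $Qh(X)$ be the group of formal series in the $Q^\beta$ and in
the divided powers of the $t_i$, with coefficients in $h^*(X)$.

A \emph{$k$-ary kernel} is a family of even classes
\[
 u_{\beta,J}\in h(X^k\times X^J\times X\to X),
\]
compatible with bijections of $J$. It defines an operation on $Qh(X)$,
\[
 u(a_1,\dots,a_k)=\sum_{\beta,n}\frac{Q^\beta}{n!}\,
 u_{\beta,\{1,\dots,n\}}(a_1,\dots,a_k,t,\dots,t),
\]
where $1/n!$ is absorbed by the divided powers. Kernels are composed by the
bivariant product, summing over $\beta=\beta'+\beta''$ and $J=J'\sqcup J''$. This
agrees with composition of operations, and we write identities of kernels in
operator notation. A unary kernel is invertible if its leading term
$u_{0,\emptyset}$ is the identity.

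\begin{definition*}
The \emph{quantum invariants} of $X$ form the ternary kernel
\[
 \sW_{\beta,J}=(\ev_1,\ev_2,\ev_3,\ev_J,\ev_0)_*
 \Bigl(\prod_{i=0}^3p_i^*[\mathrm{pt}]\cdot[\bM]\Bigr).
\]
\end{definition*}

The kernel $\sW$ is symmetric in its three arguments. For $\beta=0$, the stack
$M$ is the product of $X$ with a Fulton--MacPherson space of $\pp^1$, and
$\cN=0$. Hence
\begin{equation}\label{e:point}
 \sW(a,b,c)|_{Q=0}=w(t)\,abc,\qquad w(0)=1 .
\end{equation}
In particular $\sG=\sW(\,\cdot\,,1,1)$ is invertible. We define
\begin{equation}\label{e:product}
 a*b=\sG^{-1}\sW(a,b,1).
\end{equation}

\subsection{Splitting}

\begin{proposition}\label{p:split}
$\sW(a,b,c)=\sW(a*b,1,c)$.
\end{proposition}

\begin{proof}
This is an identity of kernels, so it suffices to treat $h=MU$. Let $T$ act on
$\pp^1$, and let $z$ be the Euler class of its standard character. Lift $\sW$ to
an equivariant kernel $\sW^T$, using the class $[0]$ at the markings $1,2$ and
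the class $[\infty]$ at the markings $3,0$. Let $\mathcal S$ be the
multiplicative set generated by the $n$-series $[n](z)$, $n\ne0$.

We need two facts. First, push-forward from the fixed locus of a scheme $Z$ is an
isomorphism after inverting $\mathcal S$. Indeed, the bivariant group of
$Z\setminus Z^T$ is a module over $MU^*_T(Z\setminus Z^T)$, in which an element
of $\mathcal S$ vanishes \cite{tD}. Second, inverting $\mathcal S$ is injective
on kernels. Their coefficients are power series in $z$ over the cobordism of a
finite CW pair. By Landweber's theorem \cite{La}, this module has a finite
filtration whose quotients are shifts of $MU^*$ or of
$MU^*/(p,v_1,\dots,v_{k-1})$. These are domains over which $[n](z)\ne0$.

Let $D\to Y\times\af^1$ be the deformation to the normal bundle of the fixed
locus of $Y$. Pulling back $(M,\cN,\nu)$ gives a presentation over
$(P\times\af^1,X\times\af^1)$. Its localized class is pushed forward from
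$\ul M^T\times\af^1$. By base change and homotopy invariance, the fixed point
contributions of $\bM$ equal those of the fibre over $0\in\af^1$.

A fixed map consists of a component $\{x\}\times\pp^1$ with stable maps attached
over $0$ and $\infty$. The point classes vanish unless the markings $1,2$ lie
over $0$ and the markings $3,0$ lie over $\infty$. The remaining fixed components
of $Y$ are $Y_0\times_PY_\infty$, where
\[
 Y_0=\mbar_{0,\{1,2,\bullet\}\sqcup J'}(P,\beta'),\qquad
 Y_\infty=\mbar_{0,\{\bullet,3,0\}\sqcup J''}(P,\beta'').
\]
The normal bundle is $N_0\oplus N_\infty$, where
$N_i=(\so\oplus\mathcal L_\bullet^{-1})\otimes T_i\pp^1$ on $Y_i$ and
$\mathcal L_\bullet$ is the cotangent line. Its summands move and smooth the
nodes. Restricting sections to the curve over $\infty$ gives, by
\eqref{e:convex}, an exact sequence
\[
 0\to H^0(C_0,f^*N(-\bullet))\to\cN\to H^0(C_\infty,f^*N(-x_0))\to0 .
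\]
So this part of the special fibre is a gluing. The first presentation has
ambient space $N_0$, mapping to $P$ by $\ev_\bullet$. The second has ambient
space $N_\infty$, mapping to $P$ by $\ev_0$.

Let $\Phi$ and $\Psi$ be the binary kernels formed by their fixed point
contributions, including the point classes. By Proposition~\ref{p:glue},
\[
 \sW^T(a,b,c)=\Psi(\Phi(a,b),c).
\]
The leading terms of $\Phi$ and $\Psi$ are the cup product, since there the two
point classes cancel $e(N_i)$. So there is a localized kernel $\mu$ with
$\Phi(\mu(a,b),1)=\Phi(a,b)$. It satisfies
\[
 \sW^T(a,b,c)=\sW^T(\mu(a,b),1,c).
\]
Taking $c=1$ gives $\mu=\sW^T(\,\cdot\,,1,1)^{-1}\sW^T(\,\cdot\,,\cdot\,,1)$, which
has no denominators. By injectivity the identity holds before localization. Now
set $z=0$.
\end{proof}

\subsection{Grading}

\begin{proposition}\label{p:delta}
Let $G$ be a group of automorphisms of a point $(C,f)$ of $M$. Then
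$\delta(G)\ge-K_X\cdot\gamma$ for an effective curve class $\gamma$, which is
nonzero if $G\ne1$.
\end{proposition}

\begin{proof}
Up to trivial representations, the virtual tangent space is
\[
 \chi(C,f^*(T_P-N))+\bigl(\operatorname{Def}(C)-\operatorname{aut}(C)\bigr),
\]
where $C$ carries its $n$ markings. The map $f$ factors through the genus zero
curve $C/G$, which has some class $\bar\beta$ in $X$. By Riemann--Roch the moving
part of the first term has dimension $-K_X\cdot\gamma$, where
$\gamma=\beta-\bar\beta$. This class is effective. By stability it is nonzero if
$G\ne1$.

Root the tree $C$ at the component mapping onto $\pp^1$, which is fixed
pointwise. The stabilizer of any other component rotates it about the node
leading to the root. If the rotation is nontrivial, call its second fixed point
the \emph{pole} of the component. Let $a$ be the number of orbits of poles which
are neither nodes nor markings. Let $b$ be the number of orbits of
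\emph{unbalanced} nodes, those whose stabilizer acts nontrivially on the
smoothing parameter.

Invariant vector fields on a component are the vector fields on its quotient
which vanish at the branch points. Comparison with the $n$-pointed curve $C/G$
shows that the invariant part of
$\operatorname{Def}(C)-\operatorname{aut}(C)$ has dimension $n-3+a-b$. So its
moving part has dimension $b-a$.

From a pole counted by $a$, walk towards the root. As long as the nodes crossed
are balanced, each is the pole of the next component. The root has no pole, so
the walk meets an unbalanced node. The first such node determines the starting
point. Hence $b\ge a$.
\end{proof}

\section{Quantum rings}

\subsection{The ring structure}
We can now state and prove the main result.

\begin{theorem}\label{t:main}
Let $X$ be an admissible projective scheme, and let $h$ be a complex oriented
cohomology theory.
\begin{enumerate}
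\item $(Qh(X),*)$ is a (super)commutative and associative ring with unit $1$. At
$Q=0$ its product is the cup product. It is independent of the projective
embedding and natural in $h$.
\item Let $\mathcal X\to B$ be a flat projective family over a smooth curve, with
admissible fibres. For $b$ near $0\in B$, the specialization
$h^*(X_0)\to h^*(X_b)$ respects $*$, if curve classes on $X_b$ are replaced by
their images in $H_2(X_0)$.
\item For $h=K$ the product is independent of all choices. If $X$ is smooth, it is
the product \eqref{e:lee}.
\item If $-K_X$ is nef and the $e_i$ are homogeneous, the ring is graded, with
$\deg Q^\beta=-2K_X\cdot\beta$ and $\deg t_i=2-\deg e_i$. If $X$ is smooth and
Fano and $h$ is rational cohomology, it is the big quantum cohomology ring.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Commutativity, the unit and the limit $Q=0$ follow from \eqref{e:point},
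\eqref{e:product} and the symmetry of $\sW$. By Proposition~\ref{p:split},
\[
 \sG((a*b)*c)=\sW(a*b,c,1)=\sW(a,b,c).
\]
The right side is symmetric, so $*$ is associative. Independence of the embedding
was shown in Section~\ref{ss:def}, and all kernels come from $MU$.

(2) The construction of Section~\ref{ss:def} applies over
$(P\times B,\mathcal X)$. Restrict its classes to a small disc around $0$, over
which $\mathcal X$ retracts onto $X_0$. By Proposition~\ref{p:glue}, the
resulting operation $\sW$ commutes with restriction to each fibre. Hence so
does $*$.

(3) By Theorem~\ref{t:K}(1), $[\bM]$ is given by the Koszul complex of any affine
model. So it does not involve the seed or the completions.

Let $X$ be smooth. The sequence $0\to T_X\to T_P|_X\to N\to0$ makes $\nu$
compatible with the usual obstruction theories. By functoriality of virtual
pull-backs \cite{KKP,Qu}, the class $[\bM]$ is the push-forward to $\ul M$ of
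Lee's virtual structure sheaf.

We compute $\chi(\sW(a,b,1)\,c)$. The marking $3$ carries only
$p_3^*[\mathrm{pt}]=1-p_3^*\so(-1)$. The virtual structure sheaf pulls back under
the map forgetting this marking \cite[\S3.4]{Lee}. The bundle $p_3^*\so(-1)$ is
acyclic on its fibres. So the marking can be dropped. Place the other three
points at $0,1,\infty$. The corresponding fibre of the graph space is
$\mbar_{0,3+n}(X,\beta)$, with its usual obstruction theory. Thus
$\chi(\sW(a,b,1)\,c)$ is the right side of \eqref{e:lee}. Taking $b=1$ gives
$\chi(\sG(a)\,c)=((a,c))$. Therefore \eqref{e:product} gives \eqref{e:lee}.

(4) If $-K_X$ is nef, Proposition~\ref{p:delta} verifies the hypothesis of
Theorem~\ref{t:K}(2) along $M$. It then holds on a neighbourhood in any affine
model, which gives the grading. If $X$ is smooth and Fano,
Theorem~\ref{t:K}(3) applies in the same way. The computation in (3), with the
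divisor equation, then identifies the product.
\end{proof}

Conner and Floyd \cite{CF} proved that $K^*(X)=MU^*(X)\otimes_{MU^*}\zz$ for a
finite complex, where $MU^*\to\zz$ is the Todd genus. Parts (1) and (3) give the
quantum form of their theorem.

\begin{corollary}
For admissible $X$, and in particular for every smooth projective variety, the
ring $QK(X)$ is obtained from $QMU(X)$ by applying $\otimes_{MU^*}\zz$ to all
coefficients.
\end{corollary}

The lift $QMU(X)$ depends on the universal choices made in Section~2. We do not
know whether different choices give isomorphic rings.

\subsection{The hypotheses cannot be removed}\label{ss:sharp}
Both examples lie in a bundle of lines $\pp(\mathcal V\oplus\so)$ over $\pp^1$,
with $\mathcal V$ negative. The bundle $\so(1)$ is globally generated and
contracts only the section $C=\pp(\so)$. So every curve of class $d[C]$ lies
in $C$. In each example the smooth target contains $C$, with normal bundle a sum
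of copies of $\so(-1)$. Let $D$ be the $K$-class of a fibre over $\pp^1$, and put
$t=0$. Since $D^2=0$ and $\la D,D,c\ra_{0,3,C}=\chi(c|_C)$, the coefficient of
$Q^C$ in $D*D$ is $[\so_C]$.

\begin{proposition}
There is a flat projective family, with smooth general fibre $X_b$ and normal
crossing special fibre $X_0$, such that the image of $K(X_0)\to K(X_b)$ is not
closed under the quantum product. Hence Theorem~\ref{t:main} does not extend to
all local complete intersections, even for $h=K$.
\end{proposition}

\begin{proof}
Take $\mathcal V=\so(-1)^2\oplus\so(-2)$, and let $x,y,v,w$ be the fibre
coordinates on $\mathcal V\oplus\so$. Put $X_b=\{xy=b\,vw\}$. For $b\ne0$ this is a
smooth threefold, in which $C$ has normal bundle $\so(-1)^2$.

The divisors $\{x=0\}$ and $\{y=0\}$ have the same class $\ell$. For every
$\gamma\in H^4(X_0,\zz)$,
\[
 \int_{X_b}\ell\gamma=\int_{x=0}\ell\gamma+\int_{y=0}\ell\gamma
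 =2\int_{x=y=0}\gamma .
\]
But $\ell\cdot C=-1$, so $c_2(\so_C)=-[C]$ does not come from $H^4(X_0,\zz)$. Thus
$[\so_C]$ does not come from $K(X_0)$, although $D$ does.
\end{proof}

\begin{proposition}\label{p:nograding}
Let $X=\pp(\so(-1)^4\oplus\so)$ over $\pp^1$. No product on $MU^*(X)[[Q]]$ which
is graded by $\deg Q^\beta=-2K_X\cdot\beta$ specializes to the quantum
$K$-product.
\end{proposition}

\begin{proof}
Here $K_X\cdot C=2$, and $D$ lifts to $MU^2(X)$. For a graded product, the
coefficient of $Q^{2C}$ in $D*D$ would lie in $MU^{12}(X)$. This group vanishes
because $\dim X=5$. We show that the coefficient $a\in K(X)$ of $Q^{2C}$ in the
quantum $K$-product is nonzero.

The restriction of $[\so_C]$ to $C$ is $(1-\so(1))^4=0$. So \eqref{e:lee} and the
string equation give $\chi(a)=\la D,D\ra_{0,2,2C}$. The stack
$\mbar_{0,0}(C,2)$ is a $\mu_2$-gerbe over the plane of branch divisors. The
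universal double cover satisfies $f_*\so=\so\oplus(\Theta^{-1}\boxtimes\so(-1))$.
Here $\Theta^2=\so_{\pp^2}(1)$, and $\mu_2$ acts on $\Theta$ by its sign. The
obstruction bundle is $(\Theta^{-1})^{\oplus4}$. Each of two distinct fibres $D$
contributes $1+\Theta^{-1}$. Hence
\[
 \chi(a)=\chi\bigl((1+\Theta^{-1})^2(1-\Theta)^4\bigr)
 =\chi\bigl(\Theta^{-2}(1-\Theta^2)^2(1-\Theta)^2\bigr)=2,
\]
because $(1-\Theta^2)^2$ is the class of a point of $\pp^2$ and the invariant part
of $(1-\Theta)^2$ has rank $2$.
\end{proof}

\end{document}
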